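\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{fullpage,amsmath,amssymb,amsthm,booktabs,xspace}

\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}

\newcommand{\bigo}{\mathcal{O}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ax}{\operatorname{axis}}
\newcommand{\lo}{\mathit{lo}}
\newcommand{\hi}{\mathit{hi}}
\newcommand{\Hyp}{\textsc{Hypervolume}\xspace}
\newcommand{\Orth}{\textsc{Orthants}\xspace}
\newcommand{\Unit}{\textsc{UnitCubes}\xspace}
\newcommand{\Cubes}{\textsc{Cubes}\xspace}

\title{\bf The hypervolume indicator\\ in four and five dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the hypervolume indicator of $n$ points in $\R^4$ can be computed deterministically in $\bigo(n\log^7 n)$ time. The same holds for Klee's measure problem on orthants and on unit cubes in $\R^4$. The previous bound, due to Chan (FOCS'13), was $\widetilde\bigo(n^{4/3})$. In $\R^5$ we lower his $\widetilde\bigo(n^{5/3})$ to $\bigo(n^{3/2+\varepsilon})$, and we improve his exponent $d/3$ in every dimension $d\ge4$ that is not a multiple of three.

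Conversely, we reduce triangle counting in a graph with $n$ edges to eight instances of size $\bigo(n)$ of the hypervolume problem in $\R^5$. Under standard hypotheses on triangle detection, four is therefore the largest dimension with a near-linear algorithm, and $3/2$ is the optimal exponent of combinatorial algorithms in dimension five. For cubes of arbitrary sizes, the same hardness appears already in $\R^4$.
\end{abstract}

\section{Introduction}

Klee's measure problem~\cite{Kle77} asks for the volume of a union of $n$ axis-parallel boxes in $\R^d$. When all boxes have their lowest corner at the origin, the answer is called the \emph{hypervolume indicator} of the $n$ opposite corners. It is a standard measure of the quality of a set of solutions in optimization with $d$ objectives~\cite{ZT98,GFP21}. It is evaluated repeatedly during such an optimization, and $d$ is typically small. Closely related special cases are unions of orthants, of unit cubes and of arbitrary cubes.

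Each of these problems is \emph{easy}, meaning solvable in near-linear time, in low dimension, and becomes \emph{hard} as the dimension grows. For general boxes the transition is understood: the plane is easy, while $\R^3$ requires time $n^{3/2-o(1)}$ under a hyperclique hypothesis~\cite{Kun22}. The special cases are still easy in $\R^3$. In $\R^4$, the exponent for the hypervolume indicator went from $2$~\cite{OY91} to $3/2$~\cite{Cha03,YS12} to $4/3$~\cite{Cha13}, where to our knowledge it has stayed since 2013. A union of $n$ orthants in $\R^4$ can have $\Theta(n^2)$ vertices, so a fast algorithm cannot construct it. In which dimension does the hypervolume indicator stop being easy?

\subsection*{Our contribution:}
We show that dimension four is easy and that dimension five is as hard as counting triangles. We also give a combinatorial algorithm in dimension five that matches the resulting lower bound. Table~\ref{tab:results} lists the bounds.

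Our starting point is the work of Graf, Labib and Uzna\'nski~\cite{GLU17}, who proved that order comparisons and equality tests are interchangeable inside convolutions and matrix products. We use a geometric form of each of their two directions.

The first direction is \emph{scaling}. If two numbers are compared bit by bit, the outcome stays open only while their leading bits are equal. We compare one coordinate of a point with the height of the union above the remaining coordinates. An equality has one solution on an axis-parallel line, where an inequality has many. This gives a subdivision that is cut only polylogarithmically often along any such line (Lemma~\ref{lem:scaling}). In $\R^4$ the difficult features of the input lie on such lines, and everything else fits in a segment tree.

The second direction is \emph{discrete differentiation}, which recovers an equality test from a constant number of comparisons. It lets us recover an arbitrary set of edges from two unions of orthants, which gives the lower bounds.

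\begin{table}[t]
\centering\small
\begin{tabular}{llll}
\toprule
Problem & Dimension & Previous bound & This paper\\
\midrule
\Hyp, \Orth, \Unit & $4$ & $\widetilde\bigo(n^{4/3})$ \cite{Cha13} & $\bigo(n\log^7n)$\\
 & $5$ & $\widetilde\bigo(n^{5/3})$ \cite{Cha13} & $\bigo(n^{3/2+\varepsilon})$, triangle-hard\\
 & $d\ge7$, $3\nmid d$ & $\widetilde\bigo(n^{d/3})$ \cite{Cha13} & $\bigo(n^{d/3-\delta_d})$\\
All hypervolume contributions & $4$ & $\bigo(n^2)$ \cite{GF18} & $\bigo(n\log^7n)$\\
\Cubes & $4$ & $\widetilde\bigo(n^{5/3})$ \cite{Cha13} & triangle-hard\\
\bottomrule
\end{tabular}
\caption{The best earlier bounds known to us, and the new results.}
\label{tab:results}
\end{table}

\subsection*{Further applications:}
The following also take near-linear time (Section~\ref{sec:concl}).
\begin{itemize}
\item Computing all $n$ \emph{hypervolume contributions} in $\R^4$. The contribution of a point is the volume lost when that point alone is deleted.
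\item Computing the hypervolume indicator of every prefix of a sequence of $n$ points in $\R^3$.
\item Finding a largest empty axis-parallel cube among $n$ points in $\R^4$.
\end{itemize}

\section{Related work}

For \textbf{general boxes}, Overmars and Yap~\cite{OY91} gave an $\bigo(n^{d/2}\log n)$ algorithm, and Chan~\cite{Cha13} removed the logarithm for $d\ge3$.

\textbf{\Hyp} takes $\Theta(n\log n)$ time for $d=2,3$~\cite{BFLPV09}. For $d=4$, the bound $\widetilde\bigo(n^{3/2})$ was obtained by Chan~\cite{Cha03} for unit cubes and by Y\i ld\i z and Suri~\cite{YS12} for grounded boxes. The latter maintain a sum of products under updates, as our Lemma~\ref{lem:wedges} does. Bringmann~\cite{Bri12} reached the exponent $(d+2)/3$, and Chan~\cite{Cha13} reached $d/3$. Chan's recursion alternates between cutting a cell and averaging out the orthants that have at most two sides in it. In Section~\ref{sec:five} we keep this recursion and his averaging lemma, and change the cuts. That a staircase crosses few cells of a grid was exploited for empty boxes in~\cite{Cha21}.

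\textbf{\Cubes} takes $\bigo(n\log^4n)$ time in $\R^3$~\cite{Aga10} and $\widetilde\bigo(n^{(d+1)/3})$ time in general~\cite{Cha13}. Reductions among the special cases are studied in~\cite{Bri13}.

\textbf{Lower bounds} from cliques and hypercliques were given by Chan~\cite{Cha10}, K\"unnemann~\cite{Kun22}, and Gorbachev and K\"unnemann~\cite{GK23}. From them we borrow the encoding of vertices as digits of coordinates. Their bounds pass from boxes to orthants by doubling the dimension, which gives nothing below $d=6$. Dallant and Iacono~\cite{DI22} proved conditional lower bounds for maintaining the hypervolume indicator dynamically in $\R^3$.

\section{Preliminaries}

The dimension $d$ is a constant, and all boxes are axis-parallel. An \emph{orthant} is a product $O=H_1\times\dots\times H_d$ of closed half-lines. The endpoint of $H_i$ is its \emph{threshold} on axis $i$. The problem \Orth asks, for a box $D$ and $n$ orthants, for the \emph{free volume}: the volume of the part of $D$ outside all of them. After subtracting from $\vol(D)$, \Hyp is the case in which all half-lines point the same way. By reflection we take them to point upward. \Cubes and \Unit ask for the volume of a union of arbitrary cubes and of congruent cubes, respectively.

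\begin{lemma}[folklore]\label{lem:unit}
\Hyp reduces to two instances of \Unit of size at most $n+1$. \Unit reduces in $\bigo(n\log n)$ time to instances of \Orth of total size $\bigo(n)$.
\end{lemma}
\begin{proof}
Scale $D$ to $[0,1]^d$, and let $U$ be the union of the cubes $c+[0,1]^d$ over the corners $c\in D$ of the orthants. The free volume is $\vol(D\cup U)-\vol(U)$.

For the second claim, cover the projections of the cubes on each axis greedily by non-overlapping unit intervals. Each cube overlaps at most $2^d$ cells of the resulting grid, and inside each of them it coincides with an orthant.
\end{proof}

A \emph{cell} is an open box $C=C_1\times\dots\times C_d$. Partitions into cells are meant up to measure zero. A half-line either contains $C_i$, misses it, or \emph{cuts} it, the last meaning that its threshold lies in $C_i$.

\begin{definition}
If an orthant $O$ meets $C$, its set of \emph{live axes} is $\Lambda(O,C)=\{i: H_i\text{ cuts }C_i\}$. We call $O$ \emph{live in $C$} if it meets $C$ and $\Lambda(O,C)\neq\emptyset$.
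\end{definition}

An orthant that meets $C$ without being live contains $C$. If $C'\subseteq C$ and $O$ meets $C'$, then $\Lambda(O,C')\subseteq\Lambda(O,C)$.

\section{Main results}

\emph{Remark:} All algorithms are deterministic and run on a real RAM with arithmetic and comparisons. None of them uses fast matrix multiplication. General position is not assumed.

\begin{theorem}\label{th:four}
In $\R^4$, \Orth, \Hyp and \Unit can be solved in $\bigo(n\log^7n)$ time.
\end{theorem}

\begin{theorem}\label{th:five}
In $\R^5$, these three problems can be solved in $\bigo(n^{3/2+\varepsilon})$ time for every $\varepsilon>0$. For every $d\ge4$ not divisible by $3$, they can be solved in $\R^d$ in $\bigo(n^{d/3-\delta_d})$ time for some $\delta_d>0$.
\end{theorem}

\begin{theorem}\label{th:hard}
Counting triangles in a graph with $m$ edges reduces in $\widetilde\bigo(m)$ time to eight instances of size $\bigo(m)$ of either of the following: \Hyp in $\R^5$, or \Cubes in $\R^4$ with only two side lengths.
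\end{theorem}

The \emph{triangle hypothesis}~\cite{AV14} says that, for some $\delta>0$, detecting a triangle requires time $m^{1+\delta-o(1)}$. The \emph{combinatorial BMM hypothesis} is equivalent to saying that no combinatorial algorithm detects a triangle on $V$ vertices in $\bigo(V^{3-\varepsilon})$ time for any $\varepsilon>0$~\cite{VW18}. Together with Lemma~\ref{lem:unit} and~\cite{Aga10}, the theorems give the following.

\begin{corollary}
Under the triangle hypothesis, \Hyp, \Orth and \Unit are solvable in $n^{1+o(1)}$ time if and only if $d\le4$, and \Cubes is if and only if $d\le3$.
\end{corollary}

\begin{corollary}
Under the combinatorial BMM hypothesis, the optimal exponent of combinatorial algorithms for \Hyp, \Orth and \Unit in $\R^5$ is $3/2$.
\end{corollary}

\section{Warm-up}

We first set up the two techniques and apply scaling to $\R^3$. The resulting partition is reused in Section~\ref{sec:five}.

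\paragraph*{Scaling:}
Divide each side of $D$ into $2^L$ \emph{elementary} intervals, none of which is cut by an input orthant. Dividing at the thresholds and then adding arbitrary division points achieves $2^L=\bigo(n)$. Number the intervals by $L$-bit strings from left to right. Those sharing their first $\ell$ bits form a \emph{dyadic interval of level $\ell$}. A \emph{dyadic cell} is a product of dyadic intervals, possibly of different levels.

Fix $k\in\{1,2\}$ and call a cell \emph{full} if at least $k$ orthants contain it. We use $k=1$ everywhere except in Theorem~\ref{th:contrib}. For a dyadic cell $C$ that is not full and has a live orthant, define
\[
\ax(C)=\min\{\max\Lambda(O,C) : O\text{ is live in }C\}.
\]
To \emph{split} $C$ is to read one more bit of coordinate $\ax(C)$, which gives two dyadic cells. This is possible because the side in question is cut, and hence is not elementary. The rule ensures that the comparison left open on this axis is decided at only a few places.

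\begin{lemma}\label{lem:scaling}
Fix an axis $i$, a level on that axis, and a dyadic interval on each other axis. At most $2k$ of the corresponding cells have $\ax(C)=i$.
\end{lemma}
\begin{proof}
Each such cell $C$ has a witness, that is, a live orthant $O$ with $\max\Lambda(O,C)=i$. If there are more than $2k$ cells, then $k+1$ witnesses point the same way on axis $i$, say upward. Order their cells $C^1,\dots,C^{k+1}$ along axis $i$, and let $O^j$ be the witness of $C^j$. The witnesses are distinct, as their thresholds on axis $i$ lie in disjoint intervals.

Let $j\le k$. On axis $i$, the half-line of $O^j$ contains the side of $C^{k+1}$. On the other axes, $C^j$ and $C^{k+1}$ agree. So $O^j$ meets $C^{k+1}$ and $\Lambda(O^j,C^{k+1})\subseteq\{1,\dots,i-1\}$. Since $\ax(C^{k+1})=i$, this set is empty. Thus $O^1,\dots,O^k$ all contain $C^{k+1}$, which is then full, a contradiction.
\end{proof}

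\begin{theorem}\label{th:three}
For $d=3$, the uncovered part of $D$ can be partitioned into dyadic cells so that every axis-parallel line meets at most $1+2L(L+1)^2$ of them.
\end{theorem}
\begin{proof}
Starting from $D$, split until each cell is full or meets no orthant, and keep the cells of the second kind. The cells that meet a line parallel to axis $i$ form a subtree, which branches only at cells with $\ax(C)=i$. Such a cell has one of $L$ levels on axis $i$ and one of at most $L+1$ sides on each other axis. Now apply Lemma~\ref{lem:scaling}.
\end{proof}

\paragraph*{Differentiation:}
On the integers, $[y=a]=[y\ge a]-[y\ge a+1]$, where $[\cdot]$ denotes an indicator. The same identity holds for many vectors at once. Write $A^{\uparrow}$ for the set of integer vectors that are coordinatewise at least some element of $A$.

\begin{lemma}\label{lem:diff}
Let all vectors of $A\subseteq\mathbb{Z}^3$ have the same coordinate sum, and let $A'=A+\{e_1,e_2,e_3\}$. Then $[y\in A]=[y\notin A'^{\uparrow}]-[y\notin A^{\uparrow}]$ for all $y\in\mathbb{Z}^3$.
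\end{lemma}
\begin{proof}
If $y\ge a$ and $y\ne a$, then $y\ge a+e_j$ for some $j$. Hence $A^{\uparrow}=A\cup A'^{\uparrow}$. The union is disjoint because the vectors of $A'^{\uparrow}$ have a larger coordinate sum.
\end{proof}

\section{Near-linear time in dimension four}
\label{sec:four}

Here we prove Theorem~\ref{th:four}. By Lemma~\ref{lem:unit} it suffices to solve \Orth.

Call an orthant \emph{active} in a cell if it meets the cell and at least two of the axes $1,2,3$ are live. We build a tree of dyadic cells with root $D$. A cell is a leaf if it is full or has no active orthant, and otherwise it is split. The depth is at most $4L$. We show that the tree is small, and then that its leaves can be measured quickly.

\begin{lemma}\label{lem:size}
Every orthant $O$ is active in $\bigo(L^6)$ nodes. Consequently the tree has $\bigo(nL^6)$ nodes.
\end{lemma}
\begin{proof}
Let $\{a,b,c\}=\{1,2,3\}$, and let $\mathcal T$ consist of the nodes $C$ that $O$ meets with $a,b\in\Lambda(O,C)$. This set is closed under taking parents, and it suffices to bound its size.

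We first count the possible sides of a node of $\mathcal T$. A half-line cuts at most one dyadic interval per level. So there are at most $L$ possible sides on axis $a$, and at most $L$ on axis $b$. If $C\in\mathcal T$ is split along axis $4$, then axis $4$ is live for every orthant that is live in $C$, by the definition of $\ax(C)$. In particular,
\begin{equation}\label{eq:four}
C\in\mathcal T\text{ and }\ax(C)=4\quad\Longrightarrow\quad 4\in\Lambda(O,C).
\end{equation}
Hence the fourth side of a node of $\mathcal T$ is either $D_4$ or a half of a dyadic interval cut by $O$. This leaves at most $2L+1$ possibilities. There are $L$ levels on axis $c$, so by Lemma~\ref{lem:scaling} only $\bigo(L^4)$ nodes of $\mathcal T$ are split along axis $c$.

When a cell is split along an axis that is live for $O$, that axis stays live in at most one child. Therefore the subtree $\mathcal T'=\{C\in\mathcal T:4\in\Lambda(O,C)\}$ branches only at nodes split along $c$. It has $\bigo(L^4)$ leaves and $\bigo(L^5)$ nodes. Likewise, $\mathcal T$ branches only at nodes split along $c$ or $4$, and the latter lie in $\mathcal T'$ by~\eqref{eq:four}. So $\mathcal T$ has $\bigo(L^5)$ leaves and $\bigo(L^6)$ nodes.

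The second claim follows because every internal node has an active orthant.
\end{proof}

A \emph{wedge of type $i\in\{1,2,3\}$} is a set $\{x: x_i\in H,\ x_4\in H'\}$, where $H$ and $H'$ are half-lines and $H'$ cuts no elementary interval. An orthant that meets a cell without being active coincides with a wedge inside that cell. We call the elementary intervals of axis $4$ \emph{heights}, and write $\lambda(w)$ for the length of height $w$.

\begin{lemma}\label{lem:wedges}
After $\bigo(2^L)$ preprocessing, a set of wedges can be maintained under the following operations, each in $\bigo(L)$ worst-case time: insert a wedge, undo the last insertion, and report the volume of the part of a given dyadic cell outside all wedges.
\end{lemma}
\begin{proof}
Consider the wedges of type $i$ whose half-line $H'$ contains height $w$. Let $\hi_i(w)$ be the minimum of the right end of $D_i$ and the thresholds of their upward half-lines $H$. Define $\lo_i(w)$ symmetrically. Put $\mu(w)=\lambda(w)$ if $\lo_i(w)<\hi_i(w)$ for all three $i$, and $\mu(w)=0$ otherwise. The uncovered volume of $D$ at height $w$ is
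\begin{equation}\label{eq:product}
\mu(w)\prod_{i=1}^3\bigl(\hi_i(w)-\lo_i(w)\bigr).
\end{equation}

We keep the seven arrays $\mu,\lo_i,\hi_i$ in a segment tree over the heights. For each subset $A$ of the arrays, a node stores the sum $\sigma_A$, over its heights, of the product of the arrays in $A$. It also stores the maximum of each $\hi_i$ and the minimum of each $\lo_i$. Setting an array $f$ to a constant $t$ on the whole node replaces $\sigma_A$ by $t\,\sigma_{A\setminus\{f\}}$ for each $A\ni f$. With lazy propagation, we can thus assign a constant to one array on a range, or sum~\eqref{eq:product} over a range, in $\bigo(L)$ time.

For any $t$, the set $\{w:\hi_i(w)>t\}$ is empty or the complement of a union of half-lines, so it is a range. We find its ends in $\bigo(L)$ time from the stored maxima. The same holds for $\{w:\lo_i(w)<t\}$. To insert the wedge $\{x_i\ge t,\ x_4\in H'\}$, we set
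\[
\hi_i:=t\ \text{ on }H'\cap\{\hi_i>t\},\qquad \mu:=0\ \text{ on }H'\setminus\{\lo_i<t\}.
\]
These are at most three range assignments. Downward wedges are symmetric. We undo by logging all memory writes. To query a cell $C$, we insert six wedges that cover the outside of $C_1,C_2,C_3$ at all heights, sum~\eqref{eq:product} over $C_4$, and undo.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:four}]
We generate the tree depth-first, keeping the list of active orthants at each node. On entering a node $C$ we scan the list of its parent, or all orthants at the root. Those that miss $C$ are dropped and those that are active are kept. Each remaining orthant contains at least two of the sides $C_1,C_2,C_3$. We insert the wedge formed by its half-lines on the third of these axes and on axis $4$. The insertions are undone when we leave $C$. Thus, inside the current cell, the active orthants and the inserted wedges represent the input exactly.

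We must also decide whether $C$ is full, and find $\ax(C)$. Sort the wedges into twelve groups by their type and the directions of their two half-lines. In one group, the wedges with $H'\supseteq C_4$ are those whose threshold on axis $4$ lies in a prefix or a suffix of that axis. Another segment tree, with the same undo mechanism, returns in $\bigo(L)$ time the $k$ of them with the largest $H$. The cell is full if and only if at least $k$ of the returned wedges contain it. If it is not full, then some inserted wedge has the single live axis $i\le3$ if and only if a returned one does. For every other live wedge, axis $4$ is live. Hence the active list and the returned wedges determine $\ax(C)$ at every internal node.

A full leaf has free volume zero. At any other leaf, one query of Lemma~\ref{lem:wedges} gives its free volume. The leaves partition $D$, so we return the sum. By Lemma~\ref{lem:size} there are $\bigo(nL^6)$ nodes and scanned list entries, and each costs $\bigo(L)=\bigo(\log n)$ time.
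\end{proof}

\section{Dimension five and beyond}
\label{sec:five}

For Theorem~\ref{th:five} we have two ways to divide a cell: into slabs along one axis, or by Theorem~\ref{th:three} along three axes. A potential function, the soft maximum familiar from the multiplicative weights method, chooses between them.

Let $\mathcal S$ be the family of subsets of $\{1,\dots,d\}$ of size $3$ or $4$. For nonnegative weights $w=(w_S)_{S\in\mathcal S}$, put $\deg(i)=\sum_{S\ni i}w_S$. For a triple $T$ and $i\in T$, put $z_i=\sum_{S\cap T=\{i\}}w_S$ and $Z=\sum_{i\in T}z_i$, and let
\[
g_T(w)=\sum_{|S\cap T|\ge2}w_S+\min\Bigl\{Z/2,\ Z-\max_{i\in T}z_i\Bigr\}.
\]

\begin{definition}\label{def:adm}
A number $\beta\ge1$ is \emph{admissible} if there is $\tau>0$ such that every $w$ of total weight $\beta$ has either an axis $i$ with $\deg(i)\ge1$, or a triple $T$ with $w_T\ge\tau$ and $g_T(w)\ge1$.
\end{definition}

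Theorem~\ref{th:five} follows from Lemma~\ref{lem:unit} and the next two lemmas.

\begin{lemma}\label{lem:adm}
For $d=5$, the number $3/2$ is admissible. If $d\ge4$ and $3\nmid d$, then some $\beta<d/3$ is admissible.
\end{lemma}

\begin{lemma}\label{lem:rec}
If $\beta$ is admissible, then \Orth can be solved in $\bigo(n^{(1+\varepsilon)\beta})$ time for every $\varepsilon>0$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:adm}]
Let $d=5$, let the total weight be $3/2$, and suppose all degrees are below $1$. Then $\sum_S|S|w_S<5$, so the ten triples have total weight above $1$. The heaviest triple $T$ has $w_T>1/10$. The only set meeting $T$ in exactly $\{i\}$ is the triple $\{i\}\cup T^c$. So $z_i\le w_T$ and $z_i+w_T\le\deg(i)<1$, whence $z_i<1/2$. Also $Z\le\deg(j)<1$ for $j\in T^c$. Every set meets $T$, so $g_T(w)=3/2-\max\{Z/2,\max_iz_i\}\ge1$.

Now let $3\nmid d$ and let the total weight be $d/3$. We claim that
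\[
G(w)=\max\Bigl\{\max_i\deg(i)-1,\ \max_T\min\{w_T,\,g_T(w)-1\}\Bigr\}>0.
\]
Suppose not. Then $\sum_S|S|w_S\le d$, so only triples have positive weight and all degrees equal $1$. Call two axes \emph{twins} if they lie in the same triples of positive weight. Let $T$ be such a triple. Summing its three degrees shows that the first alternative in $g_T$ has value $(3-w_T)/2$. The second is the total weight of the sets that meet a certain pair of axes of $T$. Both values are at least $1$, and either equals $1$ only if $T$ contains twins. So every triple of positive weight contains twins. It is then a twin class of size three, or the union of a class of size two and a class of size one. As all degrees are $1$, the total weight of triples of the last kind equals both the number of classes of size two and the number of classes of size one. Hence $3\mid d$, a contradiction.

By compactness, $G\ge\theta$ for some $\theta\in(0,1/3]$. Since $\deg$ and $g_T$ are homogeneous, $\beta=d/(3(1+\theta))$ is admissible with $\tau=\theta/(1+\theta)$.
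\end{proof}

To prove Lemma~\ref{lem:rec} we need Chan's way of removing orthants with at most two live axes. A \emph{basic function} on a cell is a product of step functions $h_1(x_1)\cdots h_d(x_d)$ and of the indicator that $x$ avoids a set of orthants, each with at most two live axes. Its \emph{size} is the total number of steps and orthants. Appendix~\ref{sec:avg} proves the lemma in the form we use.

\begin{lemma}[cf.~\cite{Cha13}]\label{lem:avg}
There is a constant $c_d$ with the following property. Given a basic function $F$ of size $s$ and a grid with $s'$ intervals in total on its $d$ axes, one can compute in $\widetilde\bigo(s+s')$ time at most $c_d$ basic functions of size $\bigo(s')$ whose sum has the same integral as $F$ over every grid cell.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:rec}]
An instance consists of a cell $C$, a list of $m$ orthants with at least three live axes each, and a basic function $F$ of size $\bigo(m+1)$. We want the integral of $F$ over the uncovered part of $C$. If $m=0$, Lemma~\ref{lem:avg} with the trivial grid finds it in constant time.

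Otherwise we choose $\bigo(1)$ disjoint subcells that cover the uncovered part. A subcell $C'$ contained in an orthant is discarded. In any other subcell, we drop the orthants that miss it and multiply $F$ by the indicator of avoiding those with at most two live axes. We then apply Lemma~\ref{lem:avg} to the grid formed by the thresholds of the rest. Their union consists of grid cells, so the answer for $C'$ is the sum of the answers to at most $c_d$ new instances. This takes $\widetilde\bigo(m)$ time. The input, with $F=1$, is turned into instances in the same way.

\emph{The potential.} Let $\gamma=(1+\varepsilon)\beta$. We fix constants $r,\eta,M$ below, in this order, with $r$ a power of two. For $S\in\mathcal S$, let $m_S(C)$ count the listed orthants that meet $C$ with $S\subseteq\Lambda(O,C)$. Define
\[
p_S=\bigl(M^{|S|-3}m_S(C)\bigr)^{\eta},\qquad \Phi(C)=\Bigl(\sum_Sp_S\Bigr)^{\gamma/\eta},\qquad \pi_S=\frac{p_S}{\sum_{S'}p_{S'}},\qquad w_S=\beta\pi_S .
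\]
Then $\Phi(C)=\Theta(m^\gamma)$. For a subcell $C'$, let $\rho_S=m_S(C')/m_S(C)\le1$, with $0/0=0$, and let $\hat\rho_S=\max\{\rho_S,r^{-3}\}$. As $\eta\to0$, weighted power means of numbers in $[r^{-3},1]$ tend uniformly to the weighted geometric mean. Choose $\eta$ so that they are at most twice as large. Then
\begin{equation}\label{eq:ratio}
\frac{\Phi(C')}{\Phi(C)}=\Bigl(\sum_S\pi_S\rho_S^\eta\Bigr)^{\gamma/\eta}\le2^\gamma P(C')^{1+\varepsilon},\qquad\text{where }P(C')=\prod_S\hat\rho_S^{\,w_S}.
\end{equation}
Put $M=r(\beta/\tau)^{1/\eta}$. We choose the subcells according to the two cases of Definition~\ref{def:adm}.

\emph{An axis with $\deg(i)\ge1$.} For each $S\ni i$, divide $C_i$ at the $r$-quantiles of the thresholds of the orthants counted by $m_S(C)$. Together these give $\bigo(r)$ open slabs, and in each of them $\hat\rho_S\le1/r$ for all $S\ni i$. So $P(C')\le1/r$ and
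\begin{equation}\label{eq:slab}
\sum_{C'}P(C')^{1+\varepsilon}=\bigo(r^{-\varepsilon}).
\end{equation}

\emph{A triple with $w_T\ge\tau$ and $g_T(w)\ge1$.} Divide each side $C_i$, $i\in T$, into $r$ open intervals, each containing at most $m_T(C)/r$ thresholds of the orthants counted by $m_T(C)$. Take the orthants with $\Lambda(O,C)=T$, project them to the axes in $T$, and shrink each to the largest orthant aligned with this grid. Apply Theorem~\ref{th:three} to the shrunken orthants, with $2^L=r$, and extend the resulting cells by the other sides of $C$. This takes $\bigo(m)$ time. It gives at most $r^3$ subcells, and everything outside them is covered.

We first bound $\rho_T$. Suppose $\Lambda(O,C)=\Lambda(O,C')=T$. The shrunken copy of $O$ misses $C'$, so on some axis of $T$ the threshold of $O$ lies in the first or last grid interval of $C'$. There are at most $6m_T(C)/r$ such orthants. Every other orthant counted by $m_T(C')$ is counted by $m_Q(C)$ for one of the $d-3$ sets $Q\supset T$ of size four. From $\pi_T\ge\tau/\beta\ge(\tau/\beta)\pi_Q$ and the choice of $M$ we get $m_Q(C)\le m_T(C)/r$. Therefore $\hat\rho_T\le(d+3)/r$, and $P(C')\le\hat\rho_T^{\,\tau}=\bigo(r^{-\tau})$.

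Next we bound $\sum_{C'}P(C')$. In the projection to $T$, each axis-parallel line meets at most $\kappa=\bigo(\log^3r)$ subcells. If $|S\cap T|\ge2$, then two thresholds of an orthant counted by $m_S(C)$ define such a line, and the line meets every subcell in which that orthant is still counted. If $S\cap T=\{i\}$ and $S'\cap T=\{j\}$ with $i\ne j$, the same holds for a pair of orthants, using the threshold of the first on axis $i$ and of the second on axis $j$. Passing from $\rho$ to $\hat\rho$ adds at most $r^{-3}$ per subcell. In the two situations we obtain, respectively,
\[
\sum_{C'}\hat\rho_S\le\kappa+1\qquad\text{and}\qquad\sum_{C'}\hat\rho_S\hat\rho_{S'}\le\kappa+1 .
\]
For $z_i>0$, let $f_i=\prod_{S\cap T=\{i\}}\hat\rho_S^{\,w_S/z_i}$. The inequality of arithmetic and geometric means gives $\sum_{C'}f_if_j\le\kappa+1$ for $i\ne j$.

Say $T=\{1,2,3\}$ and $z_1\ge z_2,z_3$. If $z_1\le z_2+z_3$, put $y_{ij}=z_i+z_j-Z/2$. Otherwise put $y_{12}=z_2$, $y_{13}=z_3$ and $y_{23}=0$. These numbers are nonnegative, those involving $i$ sum to at most $z_i$, and all three sum to $\min\{Z/2,Z-z_1\}$. Since all factors are at most $1$,
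\[
P(C')\le\prod_{|S\cap T|\ge2}\hat\rho_S^{\,w_S}\prod_{y_{ij}>0}(f_if_j)^{y_{ij}} .
\]
The exponents on the right sum to $g_T(w)\ge1$. Lower them until they sum to $1$ and apply H\"older's inequality. This gives $\sum_{C'}P(C')\le\kappa+1$, and so
\begin{equation}\label{eq:triple}
\sum_{C'}P(C')^{1+\varepsilon}=\bigo(r^{-\varepsilon\tau}\log^3r).
\end{equation}

\emph{Running time.} The constants in~\eqref{eq:slab} and~\eqref{eq:triple} do not depend on $r$, $\eta$ or $M$. By~\eqref{eq:ratio}, a large enough $r$ ensures $c_d\sum_{C'}\Phi(C')\le\Phi(C)/2$. The total potential thus halves from each level of the recursion to the next. An instance with $m\ge1$, together with its children that have no orthants, costs $\widetilde\bigo(m)=\bigo(\Phi(C))$ time. The total time is $\bigo(n^\gamma)$.
\end{proof}

\section{Triangle counting and volumes}

\begin{proof}[Proof of Theorem~\ref{th:hard}]
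Let the vertices be $0,\dots,V-1$, with $V\le2m$, and let $E$ be the set of ordered adjacent pairs. Write $\bar a=V-1-a$. Identify each integer point $x$ of
\[
D=[0,V^2)\times[0,V^2)\times[0,V)\times[0,V)\times[0,V^2)
\]
with the unit cube $x+[0,1)^5$. Define
\begin{align*}
\varphi_1(x)&=(x_1,\ V\lfloor x_2/V\rfloor,\ x_3), & A_1&=\{(pV+q,\ \bar pV,\ \bar q):(p,q)\in E\},\\
\varphi_2(x)&=(V\lfloor x_1/V\rfloor,\ x_2,\ x_4), & A_2&=\{(pV,\ \bar pV+s,\ \bar s):(p,s)\in E\},\\
\varphi_3(x)&=(Vx_3,\ x_4,\ x_5), & A_3&=\{(\bar qV,\ \bar s,\ qV+s):(q,s)\in E\}.
\end{align*}
We have $\varphi_1(x)\in A_1$ and $\varphi_2(x)\in A_2$ exactly when
\begin{equation}\label{eq:path}
(x_1,x_2,x_3,x_4)=(pV+q,\ \bar pV+s,\ \bar q,\ \bar s)\qquad\text{with }(p,q),(p,s)\in E.
\end{equation}
Then $\varphi_3(x)\in A_3$ says that $(q,s)\in E$, and it determines $x_5$. So $\sum_x\prod_{j=1}^3[\varphi_j(x)\in A_j]$ is six times the number of triangles.

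Every vector of every $A_j$ has coordinate sum $V^2-1$, so Lemma~\ref{lem:diff} applies. Each coordinate of $\varphi_j$ is a nondecreasing function of one variable, so each condition $\varphi_j(x)\ge a$ defines an upward orthant in $D$. Hence $[\varphi_j(x)\in A_j]$ is the difference of two indicators, each of avoiding $\bigo(m)$ upward orthants. Expanding the product expresses the count as a signed sum of eight free volumes. This proves the claim for \Hyp.

For \Cubes, drop the fifth axis and scale the first two by $V^{-2}$. The domain becomes $D'=[0,1]^2\times[0,V]^2$. Let $K\subseteq D'$ be the union of the unit cubes
\[
[0,1]^2\times[\bar q,\bar q+1]\times[\bar s,\bar s+1],\qquad(q,s)\in E.
\]
The grid cell of a point~\eqref{eq:path} has volume $V^{-4}$, and it lies in $K$ exactly when $(q,s)\in E$. Expanding only the first two indicators shows that six times the number of triangles is $V^4$ times a signed sum of four terms $\vol(K\setminus U)$, each $U$ a union of $\bigo(m)$ upward orthants. Replace the orthant with corner $c\in D'$ by the cube $c+[0,V]^4$, which agrees with it on $D'$. If $U'$ is the union of these cubes, then $\vol(K\setminus U)=\vol(K\cup U')-\vol(U')$.
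\end{proof}

\section{Conclusion}
\label{sec:concl}

We finish with the applications announced in the introduction. Two of them use the theorem of Baur and Strassen~\cite{BS83}: a straight-line program of length $s$ for a polynomial can be turned, in $\bigo(s)$ time, into one of length $\bigo(s)$ for all of its first partial derivatives.

\begin{theorem}\label{th:contrib}
All hypervolume contributions of $n$ points in $\R^4$ can be computed in $\bigo(n\log^7n)$ time.
\end{theorem}
\begin{proof}
All orthants point upward. Let $e_O$ be the volume of the part of $D$ covered by $O$ alone. We compute $\sum_Ou_Oe_O$ without ever branching on the weights $u_O$, and then differentiate. Run the algorithm of Section~\ref{sec:four} with $k=2$. Full leaves contribute nothing, so only Lemma~\ref{lem:wedges} has to be replaced.

Among the wedges of type $i$ present at height $w$, let $a_i(w)\le b_i(w)$ be the two smallest thresholds on axis $i$, and let $u_i(w)$ be the weight belonging to the first. Missing thresholds are the right end of $D_i$, with weight $0$. For a leaf $C$, let $\psi_i(t)$ be the length of $C_i\cap(-\infty,t)$. The leaf contributes
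\begin{equation}\label{eq:excl}
\sum_{w\subseteq C_4}\lambda(w)\sum_{i=1}^3u_i(w)\bigl(\psi_i(b_i(w))-\psi_i(a_i(w))\bigr)\prod_{j\in\{1,2,3\}\setminus\{i\}}\psi_j(a_j(w)).
\end{equation}
Put $v_i=(1,a_i,b_i,u_i,u_ia_i,u_ib_i)$. Each node of a segment tree stores $\sum_w\lambda(w)\,v_1\otimes v_2\otimes v_3$ and the values of the $v_i$ at its last height. With lazy propagation, a linear map can be applied to $v_i$ on a range in $\bigo(L)$ time. The arrays $a_i$ and $b_i$ are nonincreasing, so we can also locate any value in them in $\bigo(L)$ time.

Consider inserting a wedge of type $i$ with threshold $t$ and weight $u$. Among its heights, we set $(a_i,b_i,u_i):=(t,a_i,u)$ on the range where $t<a_i$, and $b_i:=t$ on the range where $a_i\le t<b_i$ held before the insertion. Both maps are linear in $v_i$. For a query, $C_4$ breaks into $\bigo(1)$ ranges on which each $a_i$ and $b_i$ stays in one affine piece of $\psi_i$. On each such range,~\eqref{eq:excl} is a linear function of the stored sum. All operations take $\bigo(L)$ time.
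\end{proof}

\begin{corollary}
The hypervolume indicators of all prefixes of a sequence of $n$ points in $\R^3$ can be computed in $\bigo(n\log^7n)$ time.
\end{corollary}
\begin{proof}
Give the $j$-th orthant the fourth half-line $[j-1,\infty)$ and let $D_4=(0,n)$. Treat the initial entries $\lambda(w)$ of the array $\mu$ as variables. The algorithm never branches on them. For $w\subseteq(j-1,j)$, the derivative of the output with respect to $\lambda(w)$ is the free volume left by the first $j$ orthants.
\end{proof}

\begin{corollary}
Given $n$ points in a box in $\R^4$, the side length of a largest cube inside the box with no point in its interior can be found in $\bigo(n\log^8n)$ time.
\end{corollary}
\begin{proof}
The optimum exceeds $s$ if and only if the cubes of side $s$ centered at the points leave positive free volume in the box shrunk by $s/2$ on every side. Theorem~\ref{th:four} decides this, after clipping the instances of Lemma~\ref{lem:unit} to that box. The optimum is a difference of two coordinates of the points or of the box, since otherwise the cube could be enlarged along every axis. We binary search over these differences by selection in sorted matrices, which takes $\bigo(n)$ time per step~\cite{FJ84}.
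\end{proof}

We have not tried to optimize the power of the logarithm in Theorem~\ref{th:four}. Our bounds for $d\ge7$ are not explicit, and we obtain no improvement when $d$ is a multiple of three. The first unresolved case is $\R^6$, where the exponent is at most $2$~\cite{Cha13} and conditionally at least $3/2$~\cite{Kun22}. It is also open whether fast matrix multiplication helps in $\R^5$.

\appendix
\section{Averaging basic functions}
\label{sec:avg}

\begin{proof}[Proof of Lemma~\ref{lem:avg}]
The argument is Chan's~\cite{Cha13}. Group the orthants of $F$ by their two live axes and their directions. Avoiding one group is a staircase condition: it bounds either of its two variables by a monotone step function of the other. Conversely, a comparison between monotone step functions of two different variables is, up to measure zero, a staircase condition with corners at their breakpoints. Conditions on a single variable are absorbed into the $h_i$.

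We average over the grid one axis at a time. Let $(a(x_1),b(x_1))$ be the grid interval containing $x_1$, and replace $F$ by
\[
\frac{1}{b(x_1)-a(x_1)}\int_{a(x_1)}^{b(x_1)}F(t,x_2,\dots,x_d)\,dt .
\]
This preserves the integral over each grid cell. The variable $t$ has $\bigo(d)$ lower and upper bounds, including $a(x_1)$ and $b(x_1)$, and each is a monotone step function of one variable. Split into cases according to the largest lower bound $\ell$ and the smallest upper bound $u$, breaking ties in a fixed order, and require $\ell<u$. Each case is described by $\bigo(d)$ comparisons of the kind above. In it, the integral of $h_1$ is $J(u)-J(\ell)$, where $J$ is an antiderivative of $h_1$. Both terms are step functions of one variable.

By sorting and merging breakpoints, we thus obtain $\bigo(d^2)$ basic functions of size $\bigo(s+s')$ whose breakpoints in $x_1$ all lie on the grid. No new breakpoints appear in the other variables. After all $d$ axes we have a constant number of basic functions with every breakpoint on the grid. Each of their step functions and staircases has $\bigo(s')$ steps.
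\end{proof}

\end{document}
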